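# Extended modules, Kähler differentials, and algebraization of complete local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a complete Noetherian local algebra with coefficient field $k$ of characteristic zero. We show that $A$ is the completion of a finitely generated $k$-algebra if and only if its module of Kähler differentials is the direct sum of a finitely generated module and a flat module. For $k$ algebraically closed, this fails exactly when the singularities along one of finitely many subvarieties of $\operatorname{Spec}A$ have moduli that are functionally dependent but algebraically independent. Thus the obstruction found by Whitney in 1965 is the only one.

We also determine, in every characteristic, which finitely generated modules over the completion of an excellent local ring $R$ are direct summands of extended modules. When $R$ contains $\mathbb Q$, they are the modules admitting a connection over $R$.

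## Introduction

Let $(R,\mathfrak m)$ be an excellent local ring with completion $S$. An $S$-module is *extended* if it is isomorphic to $S\otimes_RM$ for a finitely generated $R$-module $M$. A complete local algebra with coefficient field $k$ is *algebraizable* if it is $k$-isomorphic to the completion of a finitely generated $k$-algebra at a maximal ideal. We study three questions of descent: (1) Which finitely generated $S$-modules are direct summands of extended modules? (2) If $R$ is Henselian, which ones are extended? (3) Which complete local algebras are algebraizable?

Frankild, Sather-Wagstaff and Wiegand [FSW] posed the module questions. They proved that every finitely generated module over the Henselization $R^h$ is a summand of an extended module, and showed that this can fail over $S$. Descent theorems are known in low dimension [LO], [We], for modules free on the punctured spectrum [El], and for semidualizing modules [CSW].

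Isolated singularities are algebraizable, by work of Samuel [Sa], Artin [Ar69] and Elkik [El]. Möhring and van Straten [MvS] gave sufficient conditions, for rings and for modules, which cover the case where the module of first-order deformations has finite length. On the other hand, Whitney [Wh] found a surface that is not algebraizable, because two cross-ratios along its singular line satisfy no algebraic relation. Mostowski [Mo] proved that every analytic germ is at least homeomorphic to an algebraic one. We know of no earlier necessary and sufficient condition for (3), or for (1) and (2) in arbitrary dimension.

In Section 1 we answer (1) and (2) when $R\supseteq\mathbb Q$. The only obstruction for a module $N$ is its Atiyah class in $\operatorname{Ext}^1_S(N,N)\otimes_S\Omega_{S/R}$. In Section 2 we answer them in all characteristics: over a Henselian ring $R$, the module $N$ is extended if and only if its base change to an Artinian local $R$-algebra $\Lambda$ does not depend on the choice of the $R$-algebra map $S\to\Lambda$.

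Sections 3 and 4 answer (3) in characteristic zero, and Main Theorem 4.4 collects the results. We give a criterion in terms of $\Omega_{A/k}$, and then prove that every failure of algebraizability is of Whitney's kind. One consequence is that an analytic germ with only countably many types of nearby singularities is algebraic. We do not settle (3) in positive characteristic, where the criterion in terms of differentials is false.

Our main tool is Popescu's desingularization theorem [Po]. We use it to put formal data into a family with algebraic members, following an idea of Płoski [Pł] that also underlies [Mo]. The use of Kodaira–Spencer classes to detect fields of definition goes back to Buium [Bu].

## 1. Connections and extended modules

All rings are commutative, and local rings are Noetherian. In this section and the next, $(R,\mathfrak m)$ is a local G-ring (for example, an excellent local ring), $(S,\mathfrak n)$ is its completion, and $N$ is a finitely generated $S$-module. Thus $R\to S$ is *regular*, that is, flat with geometrically regular fibers.

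**1.1. Background.** We use the following results.

(a) If a homomorphism of Noetherian rings is regular, its target is a filtered colimit of smooth algebras over its source [Po]. Hence finitely many elements and differentials, together with finitely many relations among them, can be lifted to a smooth algebra.

(b) The Henselization and strict Henselization of a local G-ring are G-rings [St, Tag 07QR].

(c) Two finitely generated modules over a local ring are isomorphic if they are isomorphic modulo every power of the maximal ideal [Gu], or if they become isomorphic after a flat local base change [EGA, (2.5.8)].

(d) A local homomorphism of complete local rings that is formally smooth for the maximal-adic topologies is regular [An].

A module over a Noetherian $R$-algebra $S'$ is *weakly extended* if it is isomorphic to a direct summand of $S'\otimes_RM$ for some finitely generated $R$-module $M$. Let $\mathfrak a(N)$ be the ideal of elements $s\in S$ such that $s\cdot\mathrm{id}_N$ factors through an extended $S$-module.

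**Lemma 1.2.**

1. *If $S'$ is a flat Noetherian $S$-algebra and $S'\otimes_SN$ is weakly extended, then $\mathfrak a(N)S'=S'$.*
2. *If $R'$ is Noetherian and is a filtered colimit of étale $R$-algebras, then every finitely generated $R'$-module is weakly extended.*
3. *$N$ is weakly extended if and only if it is extended from $R^h$.*

*Proof.* (1) The endomorphisms of $N$ that factor through extended modules form a two-sided ideal $\mathfrak J$, and $\mathfrak a(N)$ is the annihilator of the finitely generated $S$-module $\operatorname{End}_S(N)/\mathfrak J$. Since $\operatorname{Hom}$ commutes with flat base change, the hypothesis puts the identity in $S'\otimes_S\mathfrak J$. So $S'\otimes_S(\operatorname{End}_S(N)/\mathfrak J)=0$, and (1) follows.

(2) This is the argument of [FSW, (3.4), (3.5)]. The module comes from a finitely generated module $M_1$ over an étale $R$-algebra $R_1$. The diagonal $R_1\otimes_RR_1\to R_1$ splits, so $R_1\otimes_RM_1\to M_1$ has a section. Its image lies in $R_1\otimes_RM$ for some finitely generated $R$-submodule $M\subseteq M_1$.

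(3) Sufficiency follows from (2). For necessity we may assume that $R$ is Henselian. Let $N$ be the image of an idempotent $e\in S\otimes_R\operatorname{End}_R(M)$. Lift the class of $e$ modulo $\mathfrak m$ to an idempotent $e_0\in\operatorname{End}_R(M)$. Then $e$ and $e_0$ are conjugate, so $N\cong S\otimes_Re_0M$. $\square$

Let $t=(t_1,\dots,t_r)$ be variables. Given a homomorphism $\theta\colon B\to S[[t]]$ and an $r$-tuple $\tau$ of elements of $\mathfrak n$, write $\theta_\tau\colon B\to S$ for the map obtained by substituting $\tau$ for $t$.

**Lemma 1.3.** *Assume $R$ is Henselian. Let $B$ be a smooth $R$-algebra and $\sigma\colon B\to S$ an $R$-algebra map. After inverting an element of $B$ outside $\sigma^{-1}(\mathfrak n)$, there is an $R$-algebra map $\theta\colon B\to S[[t]]$ with the following properties: $\theta_0=\sigma$, and for each $c\ge1$ there is a tuple $\tau$ in $\mathfrak n^c$ with $\theta_\tau(B)\subseteq R$.*

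*Proof.* After localizing, $B$ is étale over a polynomial ring $R[z_1,\dots,z_r]$. Therefore $\sigma$ lifts uniquely to a map $\theta$ with $\theta(z_l)=\sigma(z_l)+t_l$. Choose $\tau_l\in\mathfrak n^c$ with $\sigma(z_l)+\tau_l\in R$. Then $\theta_\tau$ factors through an étale $R$-algebra. Since $R$ is Henselian and has the same residue field as $S$, the image of $\theta_\tau$ lies in $R$. $\square$

Put $\Omega=\Omega_{S/R}=\Omega_{S/R^h}$, with universal derivation $d$. Throughout the paper, modules of differentials are the ordinary ones, without completion.

**Lemma 1.4.** *The $S$-module $\Omega$ is flat, and $\Omega=\mathfrak n\Omega$. If $X$ is a finitely generated $S$-module, then $\operatorname{Ass}(X\otimes_S\Omega)\subseteq\operatorname{Ass}(X)\setminus\{\mathfrak n\}$.*

*Proof.* By (1.1a), $\Omega$ is a filtered colimit of projective modules. Also $\Omega/\mathfrak n\Omega=0$, because $R/\mathfrak m=S/\mathfrak mS$. The last assertion follows on localizing at $P$ the isomorphism
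$$\operatorname{Hom}_S(S/P,X\otimes_S\Omega)\cong\operatorname{Hom}_S(S/P,X)\otimes_S\Omega.\qquad\square$$

**1.5. The Euler operator.** Assume $S\supseteq\mathbb Q$, and put $E=\sum_lt_l\,\partial/\partial t_l$. Let $L$ be an additive operator on vectors or matrices over $S[[t]]$ that carries entries in $(t)^e$ to entries in $(t)^{e+1}$, for every $e\ge0$. Then the equation $EX=LX$ has exactly one solution with a prescribed value at $t=0$. Indeed, in $t$-degree $e\geq 1$ the equation expresses $e$ times the degree-$e$ part of $X$ in terms of the parts of lower degree.

A *connection* on $N$ is an additive map $\nabla\colon N\to\Omega\otimes_SN$ such that $\nabla(sx)=ds\otimes x+s\nabla(x)$ for $s\in S$ and $x\in N$. Connections correspond to splittings of the sequence of first-order principal parts of $N$. The class of that sequence is the *Atiyah class*
$$\operatorname{at}(N)\in\operatorname{Ext}^1_S(N,\Omega\otimes_SN)=\operatorname{Ext}^1_S(N,N)\otimes_S\Omega .$$

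**Theorem 1.6.** *Assume $R\supseteq\mathbb Q$. The following conditions are equivalent:*

1. *$N$ is a direct summand of an extended module.*
2. *$N$ is extended from $R^h$.*
3. *$N$ has a connection; that is, $\operatorname{at}(N)=0$.*

*Proof.* Conditions (1) and (2) are equivalent by (1.2). They imply (3), because $d\otimes1$ is a connection on $S\otimes_RM$ and connections pass to summands.

Assume (3). We may take $R$ Henselian. Let $\varphi$ be a presentation matrix of $N$. The connection lifts to a connection $d-\alpha$ on the free cover, where $\alpha$ is a matrix over $\Omega$. Since the lift induces a map on $N$, there is a matrix $\beta$ over $\Omega$ with
$$d\varphi=\alpha\varphi-\varphi\beta .$$

Lift $\varphi,\alpha,\beta$ and this relation to a smooth $R$-algebra $B$, and take $\theta$ as in (1.3). Let $\Phi$ be the image under $\theta$ of the lift of $\varphi$. The map $E\theta\colon B\to(t)S[[t]]$ is an $R$-derivation, so the relation gives $E\Phi=a\Phi-\Phi b$, where $a$ and $b$ have entries in $(t)$.

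By (1.5) there are matrices $U,V\equiv1\pmod{(t)}$ with $EU=aU$ and $EV=bV$. Then $E(U^{-1}\Phi V)=0$, so $U^{-1}\Phi V=\Phi(0)=\varphi$. Substituting a tuple $\tau$ with $\theta_\tau(B)\subseteq R$, we see that $\varphi$ is equivalent to a matrix over $R$. $\square$

**Corollary 1.7.** *Assume $R\supseteq\mathbb Q$. If $N_P$ is weakly extended for each non-maximal associated prime $P$ of $\operatorname{Ext}^1_S(N,N)$, then $N$ is extended from $R^h$.*

*Proof.* Each such $N_P$ has a connection, so $\operatorname{at}(N)$ vanishes at $P$. By (1.4) it vanishes at every associated prime of $\operatorname{Ext}^1_S(N,N)\otimes_S\Omega$, and hence is zero. $\square$

## 2. Arbitrary characteristic

In this section $R$ is Henselian, with no restriction on the characteristic. By (1.2), results about extended modules in this setting describe the weakly extended modules over the completion of any local G-ring. Our first step is a finite determinacy argument in the spirit of [El] and [MvS].

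**Proposition 2.1.** *If $\mathfrak a(N)$ contains a power of $\mathfrak n$, then $N$ is extended.*

*Proof.* We may assume $\dim R>0$. By prime avoidance, choose $x_1,\dots,x_s\in\mathfrak m\cap\mathfrak a(N)$ that generate an $\mathfrak m$-primary ideal and lie in no non-maximal associated prime of $S$. Each $(0:_Sx_i)$ has finite length, so there is $c\ge1$ with $(0:_Sx_i)\cap\mathfrak n^c=0$ for all $i$.

Let $\varphi$ present $N$, and let $x$ be one of the $x_i$. Since $x\cdot\mathrm{id}_N$ factors through an extended module, there are a matrix $\psi$ over $R$ and matrices $a,b,h,\alpha,\beta$ over $S$ with
$$a\varphi=\psi\alpha,\qquad b\psi=\varphi\beta,\qquad ba=x+\varphi h .$$
Lift these data, for all the $x_i$ at once, to a smooth $R$-algebra $B$, and take $\theta$ as in (1.3). Let $N_\tau$ be the module presented by the image under $\theta_\tau$ of the lift of $\varphi$.

We claim that $N_\tau\cong N_{\tau'}$ whenever the entries of $\tau-\tau'$ lie in $x\mathfrak n^c$. For the moment, let unprimed and primed letters denote images under $\theta_\tau$ and $\theta_{\tau'}$, respectively. The three relations give
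$$\bigl(x+b'(a-a')\bigr)\varphi=\varphi'\bigl(x+\beta'(\alpha-\alpha')-h'(\varphi-\varphi')\bigr),$$
since both sides equal $\varphi'\beta'\alpha-\varphi'h'\varphi$. All three differences have entries in $x\mathfrak n^c$. Thus the equation reads $xU\varphi=x\varphi'V$, with $U,V\equiv1\pmod{\mathfrak n^c}$. The entries of $U\varphi-\varphi'V$ lie in $(0:_Sx)\cap\mathfrak n^c=0$, and the claim follows.

Now choose a tuple $\tau$ in $(x_1,\dots,x_s)\mathfrak n^c$ with $\theta_\tau(B)\subseteq R$. Write $\tau$ as a sum of $s$ tuples, the $i$th lying in $x_i\mathfrak n^c$. Applying the claim $s$ times, we get $N=N_0\cong N_\tau$, and $N_\tau$ is extended. $\square$

**Lemma 2.2.** *Let $\Lambda_0\to\Gamma$ be faithfully flat and regular, and let $\Lambda$ be an Artinian local $\Lambda_0$-algebra. Let $\Lambda'$ be the localization of $\Lambda\otimes_{\Lambda_0}\Gamma$ at a minimal prime. Then $\Lambda'$ is Artinian, and $\Lambda\to\Lambda'$ is local and regular.*

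*Proof.* Let $\ell$ be the residue field of $\Lambda$. The ring $\ell\otimes_\Lambda\Lambda'$ is the localization of a geometrically reduced $\ell$-algebra at a minimal prime, so it is a separable field extension of $\ell$. Hence the maximal ideal of $\Lambda'$ is finitely generated and nilpotent. Flatness is clear. $\square$

For a ring map $u\colon S\to\Lambda$, write $u^*N=\Lambda\otimes_SN$.

**Theorem 2.3.** *Let $R$ be a Henselian local G-ring. The following conditions are equivalent:*

1. *$N$ is extended.*
2. *$u^*N\cong v^*N$ for every Artinian local $R$-algebra $\Lambda$ and all $R$-algebra maps $u,v\colon S\to\Lambda$, local or not.*

*Proof.* Clearly (1) implies (2). We prove the converse by induction on $\dim R$. By (2.1), it is enough to show that $\mathfrak a(N)\not\subseteq P$ for each prime $P\ne\mathfrak n$ of $S$.

Put $\mathfrak p=P\cap R$. Let $(R',\mathfrak m',k')$ be a strict Henselization of $R_{\mathfrak p}$, with completion $S'$, and put $R_e=R'/\mathfrak m'^e$. Note that $\dim R'<\dim R$.

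*Step 1. For each $e\ge1$ there is a finitely generated $R_e$-module $M_e$ such that $u^*N\cong\Lambda\otimes_{R_e}M_e$ for every Artinian local $R_e$-algebra $\Lambda$ and every $R$-algebra map $u\colon S\to\Lambda$.*

Let $C$ be the localization of $R_e\otimes_RS$ at a minimal prime, and put $N_C=C\otimes_SN$. Let $C'$ be the localization of $C\otimes_{R_e}C$ at a minimal prime. By (2.2), both rings are Artinian and $R_e\to C$ is regular. By hypothesis, the two base changes of $N_C$ to $C'$ are isomorphic.

Write $C$ as a filtered colimit of smooth $R_e$-algebras $B$, with $N_C=C\otimes_BN_B$ for a finitely generated $B$-module $N_B$. The isomorphism over $C'$ is defined at a finite stage. That is, for some $B$ and some non-nilpotent $g\in B\otimes_{R_e}C$,
$$N_B\otimes_{R_e}C\cong B\otimes_{R_e}N_C\quad\text{after inverting }g.$$

Write the image of $g$ in $(B/\mathfrak m'B)\otimes_{k'}(C/\mathfrak m'C)$ as $\sum g_i\otimes\ell_i$, with the $\ell_i$ linearly independent over $k'$. Some $g_i$ is nonzero. As $k'$ is separably closed and $B/\mathfrak m'B$ is smooth, this $g_i$ is nonzero at some $k'$-rational point. Lift that point to an $R_e$-algebra map $s\colon B\to R_e$. Then $(s\otimes1)(g)$ is a unit of $C$. Therefore $M_e=s^*N_B$ satisfies $C\otimes_{R_e}M_e\cong N_C$.

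Given $\Lambda$ and $u$, let $\Lambda'$ be the localization of $\Lambda\otimes_{R_e}C$ at a minimal prime. The hypothesis gives
$$\Lambda'\otimes_\Lambda u^*N\cong\Lambda'\otimes_CN_C\cong\Lambda'\otimes_{R_e}M_e .$$
By (1.1c) the isomorphism descends to $\Lambda$.

*Step 2. Passage to the limit.* Apply Step 1 for $e$ and for $e+1$ to the ring $C$ above. By (1.1c) we get $M_{e+1}/\mathfrak m'^eM_{e+1}\cong M_e$. Hence there is a finitely generated $S'$-module $M$ with $M/\mathfrak m'^eM\cong M_e$ for all $e$.

Let $\Gamma$ be the completion of a strict Henselization of $S_P$. The regular map $R_{\mathfrak p}\to S_P$ extends to a local map $S'\to\Gamma$. This map is formally smooth for the maximal-adic topologies, and so is regular by (1.1d). Applying Step 1 to the Artinian quotients of $\Gamma$, and then (1.1c), we obtain
$$\Gamma\otimes_SN\cong\Gamma\otimes_{S'}M.\tag{2.3.1}$$

*Step 3. The module $M$ satisfies (2) relative to $R'\to S'$.* Let $w_1,w_2\colon S'\to\Lambda$ be $R'$-algebra maps to an Artinian local ring. Two applications of (2.2) give a flat local map $\Lambda\to\Lambda''$ of Artinian rings and maps $\gamma_1,\gamma_2\colon\Gamma\to\Lambda''$ extending $w_1,w_2$. The composites $S\to\Gamma\to\Lambda''$ agree on $R$. By (2.3.1) and the hypothesis on $N$, the modules $w_1^*M$ and $w_2^*M$ become isomorphic over $\Lambda''$. By (1.1c) they are isomorphic.

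By (1.1b) and induction, $M$ is extended from $R'$. Now (2.3.1) and part (2) of (1.2) show that $\Gamma\otimes_SN$ is weakly extended from $R$. Part (1) of (1.2) yields $\mathfrak a(N)\Gamma=\Gamma$, so $\mathfrak a(N)\not\subseteq P$. $\square$

The next example shows that Theorem 1.6 requires its hypothesis on the characteristic.

**Example 2.4.** Let $k$ be a field, and let $R$ be the Henselization of $k[X,Y,Z]_{(X,Y,Z)}/(Y,Z)^2$. Choose $\gamma\in k[[X]]$ transcendental over $k(X)$, and put $N=S/(Y+\gamma Z)$. There are two embeddings of $k((X))$ into some field $L$ that agree on the elements algebraic over $k(X)$ and differ on $\gamma$. They induce $R$-algebra maps $u,v\colon S\to L[Y,Z]/(Y,Z)^2$, and $u^*N$ and $v^*N$ have different annihilators. So $N$ is not weakly extended.

If $k$ is perfect of characteristic $p>0$, then $S$ is generated over $R$ by $p$th powers. In that case $\Omega=0$, and $N$ has a connection.

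## 3. Algebraization and Kähler differentials

In this section $k$ is a field of characteristic zero, $S=k[[x_1,\dots,x_n]]$, and $R$ is the Henselization of $k[x]_{(x)}$, the ring of algebraic power series. The derivations $\partial_j=\partial/\partial x_j$ preserve $R$, and $\Omega=\Omega_{S/R}=\Omega_{S/k[x]}$.

Let $A=S/I$, where $I$ is generated by the entries of a column vector $f\in\mathfrak nS^q$. Every complete local $k$-algebra with residue field $k$ has this form.

**3.1. The Kodaira–Spencer class.** Let $W(f)\subseteq S^q$ be the submodule generated by $\partial_1f,\dots,\partial_nf$ and all vectors with entries in the ideal $(f)$. For a vector $F$ over $S[[t]]$, define $W(F)\subseteq S[[t]]^q$ in the same way, still using only $\partial_1,\dots,\partial_n$.

The module $T^1$ of first-order deformations of $A$ is the cokernel of the map $A^n\to\operatorname{Hom}_S(I,A)$ given by the $\partial_j$. Evaluation on $f$ embeds $T^1$ in $Q=S^q/W(f)$. Define $\kappa$ to be the class of $df\in\Omega^q$ in $Q\otimes_S\Omega$. The map $I\to A\otimes_S\Omega$ induced by $d$ is $S$-linear and $\Omega$ is flat, so
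$$\kappa\in T^1\otimes_S\Omega .$$
The condition $\kappa=0$ means that
$$df=\sum_j\omega_j\,\partial_jf+\gamma f\tag{3.1.1}$$
for some $\omega_j\in\Omega$ and some $q\times q$ matrix $\gamma$ over $\Omega$.

We would like to argue as in (1.6). However, (3.1.1) involves derivatives of $f$, and the specializations in (1.3) do not commute with the $\partial_j$. We handle this by applying Popescu's theorem twice.

**Proposition 3.2.** *If $\kappa=0$, there is a vector $F\in S[[t]]^q$ with the following properties:*

1. *$F(0)=f$.*
2. *For each $c\ge1$ there is a tuple $\tau$ in $\mathfrak n^c$ with $F(\tau)\in R^q$.*
3. *$EF\in(t)W(F)$.*

*Proof.* Choose a smooth $R$-algebra $B$, a map $\sigma\colon B\to S$, and vectors $\mathbf f,\mathbf g_j\in B^q$ lifting $f,\partial_jf$, such that (3.1.1) lifts to a relation
$$d\mathbf f=\sum_j\boldsymbol\omega_j\mathbf g_j+\boldsymbol\gamma\mathbf f$$
over $\Omega_{B/R}$. After localizing, we may assume that $B$ is étale over $R[z_1,\dots,z_r]$. Put $\mathbf f_l=\partial\mathbf f/\partial z_l$. The relation shows that
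$$\mathbf f_l\in\sum_jB\mathbf g_j+(\mathbf f)B^q.\tag{3.2.1}$$

Let $\delta_j$ be the derivation of $B$ that restricts to $\partial_j$ on $R$ and kills the $z_l$. For any $R$-algebra map $\rho\colon B\to S[[t]]$, the chain rule gives
$$\partial_j\rho(\mathbf f)=\rho(\delta_j\mathbf f)+\sum_l\rho(\mathbf f_l)\,\partial_j\rho(z_l),\qquad E\rho(\mathbf f)=\sum_l\rho(\mathbf f_l)\,E\rho(z_l).\tag{3.2.2}$$
(With an arbitrary element of $B$ in place of $\mathbf f$, the two sides of each formula are derivations that agree on $R[z]$, and hence on $B$.)

Taking $\rho=\sigma$, we see that the relations
$$\mathbf g_j=\delta_j\mathbf f+\sum_lc_{lj}\mathbf f_l\tag{3.2.3}$$
hold after mapping to $S$, with $c_{lj}=\partial_j\sigma(z_l)$. So we can factor $\sigma$ as $B\to B'\to S$, where $B'$ is smooth over $R$, in such a way that (3.2.3) holds in $B'$ for lifts $\mathbf c_{lj}$ of the $c_{lj}$.

Apply (1.3) to $B'$ to get $\theta\colon B'\to S[[t]]$, and let $\rho$ be its composite with $B\to B'$. Put $F=\rho(\mathbf f)$. Then (1) and (2) hold.

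Put $G_j=\rho(\mathbf g_j)$, and let $W'$ be the submodule of $S[[t]]^q$ generated by the $G_j$ and $(F)S[[t]]^q$. By (3.2.1), $\rho(\mathbf f_l)\in W'$. By (3.2.2) and (3.2.3),
$$\partial_jF-G_j=\sum_l\rho(\mathbf f_l)\bigl(\partial_j\rho(z_l)-\theta(\mathbf c_{lj})\bigr).$$
The factors in parentheses vanish at $t=0$, so $\partial_jF-G_j\in(t)W'$. Thus $W'=W(F)+(t)W'$, and Nakayama's lemma gives $W'=W(F)$. Now (3) follows from the second formula in (3.2.2). $\square$

**Theorem 3.3.** *The following conditions are equivalent:*

1. *$A$ is algebraizable.*
2. *$\Omega_{A/k}$ is the direct sum of a finitely generated module and a flat module.*
3. *$\kappa=0$.*
4. *Some $k$-algebra automorphism of $S$ carries $I$ to an ideal generated by elements of $R$.*

*Proof.* (4)$\implies$(1). Finitely many elements of $R$ lie in a pointed étale neighborhood of $k[x]_{(x)}$. Such a neighborhood is essentially of finite type over $k$ and has completion $S$.

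(1)$\implies$(2). Let $A$ be the completion of a local ring $C$ essentially of finite type over $k$. In the exact sequence
$$A\otimes_C\Omega_{C/k}\to\Omega_{A/k}\to\Omega_{A/C}\to0,$$
the first term is finitely generated, and the third is flat by (1.4). The derivation $C\to\Omega_{C/k}$ extends by continuity to $A\to A\otimes_C\Omega_{C/k}$. Hence the first map is a split injection.

(2)$\implies$(3). The $\partial_j$ give a splitting $\Omega_{S/k}=S^n\oplus\Omega$. Put $\overline\Omega=A\otimes_S\Omega$. Then $\Omega_{A/k}$ is the cokernel of
$$(J,\delta)\colon A^q\to A^n\oplus\overline\Omega,$$
where $J$ is the Jacobian matrix and $\delta(e_i)=df_i$. So there is an exact sequence
$$0\to H\to\Omega_{A/k}\to\operatorname{Coker}J\to0,\qquad H=\overline\Omega/\delta(\operatorname{Ker}J).\tag{3.3.1}$$
Since $H=\mathfrak nH$ and $\operatorname{Coker}J$ is finitely generated, $H=\bigcap_e\mathfrak n^e\Omega_{A/k}$.

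Write $\Omega_{A/k}=X\oplus Y$, with $X$ finitely generated and $Y$ flat. Then $H=\bigcap_e\mathfrak n^eY$, and $Y/H$ is finitely generated. Its reductions $Y/\mathfrak n^eY$ are flat over $A/\mathfrak n^eA$, so $Y/H$ is free. Therefore $H$ is a direct summand of $Y$. It follows that $H$ is flat and that (3.3.1) splits.

Because $H$ is flat, $\delta(\operatorname{Ker}J)\otimes_Ak$ embeds in $\overline\Omega\otimes_Ak=0$. Nakayama's lemma gives $\delta(\operatorname{Ker}J)=0$, so $H=\overline\Omega$. A retraction of $\Omega_{A/k}$ onto $H$ is then induced by a map $(w,\mathrm{id})\colon A^n\oplus\overline\Omega\to\overline\Omega$ that kills the image of $(J,\delta)$. Thus $\delta=-wJ$, which is (3.1.1).

(3)$\implies$(4). Take $F$ as in (3.2), and write $EF=\sum_ja_j\partial_jF+bF$, where the $a_j$ and the entries of the matrix $b$ lie in $(t)$. The derivation $E'=E-\sum_ja_j\partial_j$ of $k[[x,t]]$ satisfies $E'F=bF$.

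By (1.5) there are series $X_j\equiv x_j$ and a matrix $U\equiv1$ modulo $(t)$ with $E'X_j=0$ and $E'U=bU$. Both $U^{-1}F$ and $f(X_1,\dots,X_n)$ are killed by $E'$, and both equal $f$ at $t=0$. The uniqueness in (1.5) gives
$$F=U\cdot f(X_1,\dots,X_n).$$
Choose a tuple $\tau$ in $\mathfrak n^2$ with $F(\tau)\in R^q$. Since $X_j(x,\tau)\equiv x_j\pmod{\mathfrak n^2}$, the substitution $x_j\mapsto X_j(x,\tau)$ is an automorphism of $S$. It carries $I$ to the ideal generated by the entries of $F(\tau)$. $\square$

## 4. Moduli along subvarieties

We keep the notation of Section 3 and assume that $k$ is algebraically closed. Our aim is to translate the condition $\kappa=0$ into geometry.

**4.1. Notation.** Let $P\supseteq I$ be a prime of $S$, let $K$ be the residue field of $S_P$, and write $\bar g$ for the image of $g\in S$ in $K$. By the Jacobian criterion [Ma, §30], the gradient map
$$PS_P/P^2S_P\to K^n,\qquad g\mapsto(\overline{\partial_jg})_j,$$
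is injective. The orthogonal complement $V_P\subseteq K^n$ of its image has dimension $\dim S/P$. For $a\in V_P$, the operator $\sum a_j\partial_j$ induces a $k$-derivation $D_a$ of $K$.

We call $h_1,\dots,h_s\in K$ *functionally independent* if the linear forms $a\mapsto D_ah_i$ on $V_P$ are linearly independent. This is the usual Jacobian condition for functions on $\operatorname{Spec}S/P$.

Put $\Gamma=K[[y_1,\dots,y_n]]$, and consider the Taylor homomorphism
$$\operatorname{Tay}\colon S_P\to\Gamma,\qquad g\mapsto\sum_\alpha\frac{\overline{\partial^\alpha g}}{\alpha!}\,y^\alpha\quad(g\in S).$$
It takes a regular system of parameters to part of one, so it is faithfully flat. From now on $F=\operatorname{Tay}(f)$. The $K$-algebra $\Gamma/(F)$ is the singularity of $\operatorname{Spec}A$ at a general point of $\operatorname{Spec}S/P$.

Define $W(F)\subseteq\Gamma^q$ using the derivations $\partial/\partial y_j$, so that $Q\otimes_S\Gamma=\Gamma^q/W(F)$. Put
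$$W_0(F)=(y)\sum_j\Gamma\,\frac{\partial F}{\partial y_j}+(F)\Gamma^q\subseteq W(F).$$
Derivations of $K$ act on $\Gamma$ coefficientwise, and
$$D_aF=\sum_ja_j\,\frac{\partial F}{\partial y_j}\qquad(a\in V_P).\tag{4.1.1}$$

For $c\ge2$, the image $J_c$ of $(F)$ in $\Gamma/(y)^c$ is a $K$-point of a Grassmannian of subspaces of $k[y]/(y)^c$. The connected group $G_c=\operatorname{Aut}_k(k[y]/(y)^c)$ acts on this Grassmannian. Let $Z_c$ be the Zariski closure, over $k$, of $G_c\cdot J_c$. It is an irreducible $G_c$-variety, and every nonempty $G_c$-stable open subset of it contains $J_c$. Evaluation at $J_c$ therefore embeds the field of invariants $k(Z_c)^{G_c}$ in $K$.

The *field of moduli* $\mathcal M(P)$ is the subfield of $K$ generated by these images, for all $c$. Its elements are the rational invariants of the singularity, viewed as functions on $\operatorname{Spec}S/P$.

We call $P$ a *Whitney prime* if $\mathcal M(P)$ contains elements that are algebraically independent over $k$ but functionally dependent. This notion does not depend on the coordinates on $S$. Indeed, by the chain rule, a change of coordinates moves $J_c$ by an element of $G_c(K)$ and preserves the set of derivations $D_a$.

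**Lemma 4.2.** *A $k$-derivation $D$ of $K$ vanishes on $\mathcal M(P)$ if and only if $DF\in W_0(F)$.*

*Proof.* By Rosenlicht's theorem [Ro, Theorem 2], a dense $G_c$-stable open set $U\subseteq Z_c$ has a geometric quotient $\pi\colon U\to U/G_c$, with function field $k(Z_c)^{G_c}$. As $k$ has characteristic zero, we may shrink $U$ so that $\pi$ is smooth. The kernel of $d\pi$ at $J_c$ is then the tangent space to the orbit. It consists of the maps $J_c\to(\Gamma/(y)^c)/J_c$ induced by vector fields $\eta=\sum b_j\,\partial/\partial y_j$ with $b_j\in(y)$.

The derivation $D$ defines a tangent vector to $U$ at $J_c$, namely $g\mapsto Dg$. Its image under $d\pi$ is the restriction of $D$ to $k(Z_c)^{G_c}$. So this restriction is zero if and only if $D-\eta$ preserves $J_c$ for some $\eta$ as above, that is, if and only if
$$DF\in W_0(F)+(y)^c\Gamma^q .$$
Now apply Krull's intersection theorem. $\square$

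**Proposition 4.3.** *If $\kappa\ne0$, there are a non-maximal prime $P\in\operatorname{Ass}T^1$ and a $k$-derivation $D$ of $K$ such that $DF\notin W(F)$.*

*Proof.* Let $P$ be minimal over the annihilator of $\kappa$. By (1.4), $P$ is a non-maximal associated prime of $T^1$. The nonzero element $\kappa_P$ is killed by a power of $P$. Since $\Omega$ is flat, $\kappa_P$ lies in $H\otimes_{S_P}\Omega_P$, where $H$ is the largest finite-length submodule of $Q_P$.

Each $\Omega_P/P^e\Omega_P$ is flat, hence free, over the Artinian ring $S_P/P^eS_P$. We may therefore write
$$\kappa_P=\sum_{l=1}^sh_l\otimes\omega_l,$$
where $h_l\in H$ and the $\omega_l\in\Omega_P$ are linearly independent in $\Omega\otimes_SK$. Choose $R$-derivations $\varepsilon_i\colon S\to K$ whose associated linear forms satisfy $\varepsilon_i(\omega_l)=\delta_{il}$.

By the injectivity of the gradient map, there are $a_{ij}\in K$ such that $\varepsilon_i+\sum_ja_{ij}\partial_j$ kills $P$. This derivation induces a $k$-derivation $D_i$ of $K$, with $D_i\bar x_j=a_{ij}$. Define a derivation $\lambda_i\colon S\to\Gamma$ by
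$$\lambda_i(g)=D_i\operatorname{Tay}(g)-\sum_ja_{ij}\operatorname{Tay}(\partial_jg).$$
It kills $k[x]$, and modulo $(y)$ it equals $\varepsilon_i$. So it induces an $S_P$-linear map $\lambda_i\colon\Omega_P\to\Gamma$, and the matrix $(\lambda_i(\omega_l))$ is invertible.

The image of $\kappa_P$ under $1\otimes\lambda_i$ is the class of $\lambda_i(f)$ in $\Gamma^q/W(F)$, which is the class of $D_iF$. Suppose every $D_iF$ lies in $W(F)$. Then $\sum_lh_l\otimes\lambda_i(\omega_l)=0$ for all $i$, so $h_l\otimes1=0$ in $Q_P\otimes_{S_P}\Gamma$ for all $l$. By faithful flatness each $h_l$ is zero, contrary to $\kappa_P\ne0$. $\square$

We can now complete the list of conditions in Theorem 3.3.

**Main Theorem 4.4.** *Let $k$ be any field of characteristic zero, and let $A=k[[x_1,\dots,x_n]]/I$ with $I$ a proper ideal. The following conditions are equivalent:*

1. *$A$ is algebraizable.*
2. *$\Omega_{A/k}$ is the direct sum of a finitely generated module and a flat module.*
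3. *The Kodaira–Spencer class $\kappa\in T^1\otimes_S\Omega$ is zero.*
4. *After a formal change of coordinates, $I$ is generated by algebraic power series.*

*For algebraically closed $k$, one more equivalent condition is:*

5. *None of the finitely many associated primes of $T^1$ is a Whitney prime.*

*Proof.* The equivalence of (1)–(4) is Theorem 3.3.

(4)$\implies$(5). We may assume $f\in R^q$. Then $T^1$ is an extended module. Let $P\in\operatorname{Ass}T^1$, and put $\mathfrak p=P\cap R$. Then $P$ is associated to the reduced ring $S/\mathfrak pS$, so $PS_P=\mathfrak pS_P$. The coefficients of $F$ lie in the fraction field $K_0$ of $R/\mathfrak p$, and hence $\mathcal M(P)\subseteq K_0$.

Let $D$ be a $k$-derivation of $K_0$, and put $a_j=D\bar x_j$. Since $R$ is a colimit of étale $k[x]$-algebras, $D\bar g=\sum_ja_j\overline{\partial_jg}$ for all $g\in R$. Taking $g\in\mathfrak p$, we find that $a\in V_P$. Thus every $k$-derivation of $K_0$ is the restriction of some $D_a$. In characteristic zero, the values of a derivation on algebraically independent elements can be prescribed at will. So algebraically independent elements of $K_0$ are functionally independent.

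(5)$\implies$(3). Let $P\in\operatorname{Ass}T^1$, and let $D$ be a $k$-derivation of $K$. By (5), a transcendence basis of $\mathcal M(P)$ over $k$ is functionally independent, and in particular finite. Hence some $D_a$ agrees with $D$ on this basis, and therefore on $\mathcal M(P)$. By (4.2), $(D-D_a)F\in W_0(F)$. By (4.1.1), $D_aF\in W(F)$. Thus $DF\in W(F)$, and (4.3) shows that $\kappa=0$. $\square$

**Corollary 4.5.** *The ring $A$ is algebraizable if each non-maximal $P\in\operatorname{Ass}T^1$ satisfies one of the following conditions:*

1. *$\mathcal M(P)$ has transcendence degree at most one over $k$.*
2. *$V_P$ lies in the $K$-span of the values at $P$ of the $k$-derivations of $S$ that preserve $I$.*

*Proof.* First we show that an element $h\in K$ killed by every $D_a$ lies in $k$. The field $K$ is finite over the fraction field $L$ of a Noether normalization $k[[z_1,\dots,z_e]]$ of $S/P$. By the chain rule and a dimension count, the $D_a$ are exactly the $K$-linear combinations of the $\partial/\partial z_i$. So these derivations kill the coefficients of the minimal polynomial of $h$ over $L$. The coefficients then lie in $k$, and so does $h$.

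It follows that a single transcendental element is functionally independent. This settles case (1).

In case (2), apply $\operatorname{Tay}$ to the derivations preserving $I$. Using (4.1.1), we get $D_aF\in W_0(F)$ for all $a\in V_P$. By (4.2), every $D_a$ kills $\mathcal M(P)$, so $\mathcal M(P)=k$. $\square$

**Corollary 4.6.** *Let $(X,0)$ be a complex analytic germ, not necessarily reduced. Suppose the germs of $X$ at the points near $0$ fall into countably many isomorphism classes. Then $(X,0)$ is analytically isomorphic to a germ of a scheme of finite type over $\mathbb C$.*

*Proof.* Let $A$ be the completed local ring, presented by a vector $f$ of convergent series. Let $P\in\operatorname{Ass}T^1$, and let $Y$ be the irreducible analytic germ defined by $P\cap\mathbb C\{x\}$. The coefficients of $F$ are holomorphic functions on $Y$. Off a nowhere dense analytic subset of $Y$, the point $J_c$ specializes at $p\in Y$ to the ideal of $(X,p)$ modulo $(y)^c$.

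Isomorphic germs give $G_c$-conjugate ideals. So each element of $\mathbb C(Z_c)^{G_c}$ yields a meromorphic function on $Y$ that takes only countably many values on a dense open set. Such a function is constant, and thus $\mathcal M(P)=\mathbb C$. By (4.5), $A$ is algebraizable. Finally, analytic germs with isomorphic completions are isomorphic [Ar68, (1.6)]. $\square$

For instance, the corollary applies to Poisson germs with finitely many symplectic leaves, since Hamiltonian flows identify the germs at any two points of a leaf.

We end with three examples. The first is Whitney's, the second shows that it needs all five of its branches, and the third shows that (4.4) requires characteristic zero.

**Example 4.7.** Choose $\lambda,\mu\in k[[x_3]]$ algebraically independent over $k$, with $0,1,\lambda(0),\mu(0)$ distinct, and put
$$f=x_1x_2(x_2-x_1)(x_2-\lambda x_1)(x_2-\mu x_1).$$
The singular locus is defined by $P=(x_1,x_2)$, so $P\in\operatorname{Ass}T^1$. The tangent cone of $\Gamma/(F)$ consists of five planes through a line. Symmetric functions of their cross-ratios lie in $\mathcal M(P)$, so $\lambda$ and $\mu$ are algebraic over $\mathcal M(P)$. Thus $\mathcal M(P)$ has transcendence degree at least two, while $\dim V_P=1$. Hence $P$ is a Whitney prime.

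**Example 4.8.** Let $A=k[[x_1,x_2,x_3]]/(f)$ be reduced. Suppose that, along each component of the singular locus of dimension one, the generic transversal section is an ordinary multiple point with at most four branches. The number of components and the behavior at the origin are arbitrary. Then $A$ is algebraizable.

To see this, note that the non-maximal associated primes $P$ of $T^1$ are those of the singular curves. Over the algebraic closure $\overline K$, choose coordinates in which the curve is the $y_3$-axis. The Jacobian ideal of a reduced binary form of degree $e\le4$ contains all forms of degree greater than $e$. So a coordinate change reduces $F$ to its leading form in $y_1,y_2$.

With at most three branches, this form can be taken to have coefficients in $k$. With four, it becomes $y_1y_2(y_2-y_1)(y_2-\lambda y_1)$, with $\lambda\in\overline K[[y_3]]$. After reparametrizing $y_3$, we have $\lambda=\lambda_0$ or $\lambda=\lambda_0+y_3^s$, with $\lambda_0\in\overline K$. Therefore $\mathcal M(P)\subseteq k(\lambda_0)$, and (4.5) applies.

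**Example 4.9.** Define $A$ as in (4.7), but over an algebraically closed field of characteristic $p>0$. Then $A$ is module-finite over $A^p$, so $\Omega_{A/k}$ is finitely generated and condition (2) of (4.4) holds.

Suppose $A$ were the completion of a local ring $C$ essentially of finite type over $k$, and put $\mathfrak p=P\cap C$. Since $C\to A$ is regular and $P$ defines the singular locus, $PA_P=\mathfrak pA_P$ and $\dim C/\mathfrak p=1$. The tangent cone of $A_P$ is then obtained from that of $C_{\mathfrak p}$ by extending the residue field. So the cross-ratios $\lambda$ and $\mu$ are algebraic over the fraction field of $C/\mathfrak p$, which has transcendence degree one over $k$. This contradicts their independence, so $A$ is not algebraizable.
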